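\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\YY}{\mathcal Y}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\title{On qc compatibility of limbs of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Branner and Fagella constructed a homeomorphism between any two limbs $L_{p/q}$ and $L_{p'/q}$ of the Mandelbrot set, and conjectured that it is the restriction of a quasiconformal map. Lomonaco and Petersen proved this for the satellite copies $\M_{p/q}\subset L_{p/q}$. We prove the conjecture for the whole limbs, roots included, and we determine the order of the dilatation. The Branner--Fagella homeomorphism extends to a quasiconformal homeomorphism of the plane which is conformal almost everywhere on the limb and $Cq^3$-quasiconformal in a neighbourhood of it, where $C$ is an absolute constant. The exponent $3$ cannot be lowered.
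\end{abstract}

\section{Introduction}

Let $Q_c(z)=z^2+c$, let $K_c$ be its filled Julia set, and let $\M$ be the Mandelbrot set, that is, the set of $c$ for which $K_c$ is connected. For every irreducible $p/q\in(0,1)$ there is one parameter $c_0$ at which $Q_{c_0}$ has a fixed point of multiplier $e^{2\pi ip/q}$. Two parameter rays land at $c_0$ and cut off the open \emph{wake} $W_{p/q}$. The \emph{limb} with \emph{root} $c_0$ is $L_{p/q}=\M\cap\overline{W_{p/q}}$. It contains a satellite copy $\M_{p/q}$ of $\M$ with the same root, together with infinitely many decorations attached to that copy.

Straightening gives a homeomorphism $\chi_{p/q}:\M_{p/q}\to\M$ (\cite{DH2}, \cite{Ha}), which Lyubich proved to be quasiconformal away from the root \cite{Ly}. Lomonaco and Petersen settled what happens at the root. The map $\xi=\chi_{p'/q'}^{-1}\circ\chi_{p/q}$ has no quasiconformal extension there if $q\ne q'$ \cite{LP1}, and it extends quasiconformally to a neighbourhood of $\M_{p/q}$ if $q=q'$ \cite{LP2}.

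When the denominators agree, the entire limbs are homeomorphic. Branner and Fagella constructed by surgery a homeomorphism
$$\Phi^q_{pp'}:L_{p/q}\to L_{p'/q}$$
in \cite{BF1}. In \cite{BF2} they extended it to a neighbourhood of the limb with its root removed, the extension being quasiconformal outside the limb. They conjectured that $\Phi^q_{pp'}$ is the restriction of a quasiconformal map (see also \cite[\S1]{Lu}). The statement proved in \cite{LP2} was proposed in \cite[\S1]{LP1} as a weaker version of this conjecture. Here we prove the conjecture in full, with a bound.

\begin{teor}\label{main}
There is an absolute constant $C$ with the following property. For all irreducible $p/q$ and $p'/q$, the homeomorphism $\Phi^q_{pp'}$ extends to a quasiconformal homeomorphism $\widehat h:\C\to\C$ such that
\begin{enumerate}
\item[(a)] $\dbar\widehat h=0$ almost everywhere on $L_{p/q}$;
\item[(b)] $\widehat h$ is $Cq^3$-quasiconformal on a neighbourhood of $L_{p/q}$, root included;
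\item[(c)] $\widehat h=\xi$ on $\M_{p/q}$.
\end{enumerate}
\end{teor}

\begin{teor}\label{sharp}
There is an absolute constant $C$ such that every quasiconformal extension of $\Phi^q_{q-1,1}$ to a neighbourhood of $L_{(q-1)/q}$ has dilatation at least $q^3/C$.
\end{teor}

By (c), Theorem \ref{main} contains the main theorem of \cite{LP2}, and adds an explicit bound to it. Our proof does not use that theorem. Statement (a) includes the boundary of the limb, which is not known to have area zero.

\begin{cor}
Every limb is mapped onto itself by an orientation reversing quasiconformal homeomorphism of the plane.
\end{cor}
\begin{proof}
Take $p'=q-p$ and compose $\widehat h$ with complex conjugation.
\end{proof}

We make no claim about the size of the dilatation far from the limb. We also do not decide whether the restriction $\xi$ alone has extensions with dilatation bounded independently of $q$.

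\subsection{Strategy of the proof}

In Section \ref{dyn} we turn $Q_c$, for $c$ in a neighbourhood $\DD$ of $L_{p/q}\sm\{c_0\}$, into a quadratic polynomial $Q_{h(c)}$ whose fixed point has rotation number $p'/q$. This is a variant of the surgeries of \cite{BD}, \cite{BF1}, \cite{BF2} and \cite{J}. As in those papers, the interpolation is made in B\"ottcher coordinates. Its dilatation therefore does not depend on $c$, however close $c$ is to the root.

Section \ref{harvest} transfers this bound to $h$. The deformation is not a deformation of quadratic-like maps, because it is discontinuous across rays that reach the Julia set. We show that it is a limit of such deformations, and that $h(c)$ can be read from a Laurent coefficient, which survives the limit. For the approximations we use a holomorphic motion of vertical fibres. This idea is Lyubich's \cite{Ly}, and the resulting sharp bound appears in \cite[\S3]{LP2}; we prove the version that we need. We then show that $\dbar h=0$ almost everywhere on $\M$. The tool is the Fredholm determinant of the Ruelle operator with weight $(f')^{-2}$, which was studied for real Julia sets in \cite{LSY}.

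Once $h$ is known to be conformal on $\M$, we are free to replace it outside $\M$ by any map with the same boundary values. In Section \ref{ext} we choose such a map with dilatation $O(q^3)$, and we extend it across the root. This last step is the only one that uses parabolic implosion. Theorem \ref{sharp} is proved in Section \ref{lower}.

\subsection{Preliminaries}\label{pre}

We fix $q\ge3$, since for $q=2$ there is only one limb. We write $L$ and $W$ for the $p/q$-limb and wake. Primes mark the objects associated with $p'/q$.

\subsubsection{Rays and limbs}
Let $\beta_c(w)=w-c/(2w)+\dots$ be the inverse B\"ottcher map of $Q_c$, and let $\Phi:\C\sm\M\to\C\sm\overline\D$ be the Riemann map, so that $\beta_c(\Phi(c))=c$. On $\C\sm\overline\D$ we use the coordinates $(\theta,y)$ given by $w=e^{2\pi(y+i\theta)}$, and we put $D(w)=w^2$. Let $\OO\subset\R/\mathbb Z$ be the cycle of angle doubling with rotation number $p/q$. For $c\in W$ the rays with arguments in $\OO$ land together at a repelling fixed point $\alpha$. We use freely this and the other landing theorems for rational rays, as well as the tuning formula for arguments (\cite{DH1}, \cite{Mi}).

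From \cite[Theorems A and C]{BF1} we use two properties of $\Phi^q_{pp'}$. It is holomorphic on the interior of $L$. It sends the landing point of the parameter ray of rational argument $\theta$ to that of the ray of argument $\Theta(\theta)$. Here $\Theta$ is the conjugacy between first return maps of angle doubling which is recalled in \eqref{Theta}.

\subsubsection{Quasiconformal maps}
We use the measurable Riemann mapping theorem with parameters. For a compactly supported Beltrami coefficient, the \emph{normalized} solution is the one of the form $z+O(1/z)$ at infinity. A holomorphic motion of an open set is locally quasiconformal, and its Beltrami coefficient is a holomorphic $L^\infty$-valued function of the parameter \cite{BR}. Finally we need the following gluing lemma \cite[Ch.~I, Lemma 2]{DH2}: a homeomorphism of the plane which is the identity on a compact set, and is quasiconformal off that set, is quasiconformal, and its derivative is the identity almost everywhere on the set.

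\section{Plowing in the dynamical plane}\label{dyn}

\subsection{The model outside the unit disc}

The set $\OO$ cuts the circle into arcs $I_0,\dots,I_{q-1}$. We number them modulo $q$ in cyclic order, with $I_0$ the longest. For $j\neq0$, doubling maps $I_j$ affinely onto $I_{j+p}$. Define $e_j\in\{0,\dots,q-1\}$ by $j+e_jp\equiv0 \pmod q$. Then $|I_j|=2^{-e_j}|I_0|$. The shortest arc $I_p$ has length $1/(2^q-1)$ and consists of the arguments of the wake.

The points of $\OO+\frac12$ cut $I_0$ into $q+1$ arcs. These are the arcs $I_j+\frac12$ for $1\le j\le q-1$, and two outer arcs which doubling maps onto $I_p$. Identify each $I_j$ affinely with $[0,1]$. The $q+1$ arcs then become consecutive intervals $A_0[0,1],\dots,A_q[0,1]$, where the $A_i$ are increasing affine maps with slopes
$$2^{-q},\ 2^{-e_1},\ \dots,\ 2^{-e_{q-1}},\ 2^{-q}.$$
The $A_i$ are the inverse branches of the first return map to $I_0$. Note that $A_0=A_0'$ and $A_q=A_q'$. Let $\Theta$ be the increasing homeomorphism of $[0,1]$ with
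\begin{equation}\label{Theta}
\Theta\circ A_i=A_i'\circ\Theta,\qquad 0\le i\le q.
\end{equation}
We regard it also as a map $I_p\to I'_{p'}$.

Extend the $A_i$ to similarities of the plane, and let $\Delta=\{(x,y):0\le y\le\min(x,1-x)\}$.

\begin{lemma}
There is a quasiconformal homeomorphism $H_0$ of $\Delta$ which equals $\Theta$ on the base, is the identity on the two upper sides, and satisfies $H_0A_i=A_i'H_0$ for all $i$.
\end{lemma}
\begin{proof}
The closure $\Pi$ of $\Delta\sm\bigcup A_i\Delta$ is a simple polygon. Map $\partial\Pi$ to $\partial\Pi'$ by the identity on the upper sides of $\Delta$, and by $A_i'A_i^{-1}$ on those of $A_i\Delta$. Extend this to a piecewise affine homeomorphism $\Pi\to\Pi'$. The functional equations then define $H_0$ on all the polygons $A_{i_1}\cdots A_{i_n}\Pi$, with the same dilatation. These polygons tile $\Delta$ minus its base, and their diameters tend to zero. The map is the identity on the whole of the upper sides because $A_0=A_0'$ and $A_q=A_q'$.
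\end{proof}

Put $\gamma(\theta)=\dist(\theta,\OO)$ and
$$E=\{(\theta,y):y>0,\ y\ge\gamma(\theta)\},\qquad E^*=D^{-1}(E).$$
Since $\gamma(2\theta)\le2\gamma(\theta)$, we have $E\subset E^*$. Below $E$ lie $q$ triangles $\Delta_j$ with bases $I_j$, and we identify each of them with $\Delta$. Below $E^*$ lie the $\Delta_j$ with $j\ne0$, and the triangles $A_i\Delta\subset\Delta_0$.

Define a quasiconformal homeomorphism $H$ of $\C\sm\overline\D$ as follows. It is $H_0:\Delta_j\to\Delta_j'$ on each triangle. On $E$ it is a piecewise affine map onto $E'$ which is the identity for $y\ge1$. Let $\rho:\Delta_j\to\Delta_{j+p'-p}$ be given by the identifications with $\Delta$. Then $H(E^*)=E'^*$, and
\begin{equation}\label{model}
H^{-1}DH=\rho D\quad\text{on the triangles below }E^*.
\end{equation}
Indeed, $DH$ and $H\rho D$ both act as $H_0:\Delta_j\to\Delta'_{j+p'}$ for $j\ne0$, and both act as $H_0A_i^{-1}:A_i\Delta\to\Delta'_{i+p'}$ inside $\Delta_0$.

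\subsection{The surgery}

Let
$$\DD=(L\sm\{c_0\})\cup\Phi^{-1}(\operatorname{int}\Delta_p).$$
This is a Jordan domain, bounded by $c_0$ and two oblique parameter rays. For $c\in\DD$, the map $\beta_c$ extends univalently along rays to a neighbourhood of $E^*$, and $c\notin\beta_c(E)$. The cones of $E$ at the points of $\OO$ are mapped to sets that shrink to $\alpha$. This is because they are swept out by univalent pull-backs of a compact piece, and these pull-backs converge to $\alpha$ along the ray.

The complement of $\beta_c(E)\cup\{\alpha\}$ is therefore a union $\YY$ of $q$ Jordan domains $Y_j$, which correspond to the $\Delta_j$. We have $c\in Y_p$. The set $\YY^*=Q_c^{-1}(\YY)$ consists of the domains $\pm Y_j$ for $j\neq0$, mapped conformally onto $Y_{j+p}$, and of a domain $Z\ni0$, mapped onto $Y_p$ with degree two. Thus $\pi_j=Q_c^{e_j}:Y_j\to Y_0$ is conformal. Define $\rho_c=\pi_{j+p'-p}^{-1}\pi_j$ on $Y_j$, and
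$$g_c=\begin{cases}\rho_c\circ Q_c&\text{on }\YY^*,\\ \beta_c\circ H^{-1}DH\circ\beta_c^{-1}&\text{on }\beta_c(E^*),\end{cases}
\qquad g_c(\pm\alpha)=\alpha .$$
By \eqref{model}, $g_c$ is continuous. It is uniformly quasiregular off two points and finitely many analytic arcs, so it is quasiregular. It equals $Q_c$ near infinity, so it has degree two. Its critical point is $0$.

Now let $\mu$ be any Beltrami coefficient on $E^*$ which vanishes for $y\ge1$ and has $\|\mu\|_\infty\le k$, where $0<k<1$. Let $\mu_c$ be the coefficient which equals $(\beta_c)_*\mu$ on $\beta_c(E^*)$, is $Q_c$-invariant on $\YY^*$, and vanishes on $K_c$. Let $\psi_c$ be the normalized solution for $\mu_c$, and define $h_\mu(c)$ by
\begin{equation}\label{coef}
\psi_c(\beta_c(w))=w-\frac{h_\mu(c)}{2w}+O(w^{-2}).
\end{equation}
When $\mu$ is the Beltrami coefficient of $H$ we write $h$ for $h_\mu$.

\begin{prop}\label{surgery}
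Let $\mu$ be the coefficient of $H$, let $K=(1+k)/(1-k)$, and let $c\in\DD$.
\begin{enumerate}
\item $\psi_cg_c\psi_c^{-1}=Q_{h(c)}$, and $\psi_c\beta_c=\beta_{h(c)}H$ on $E^*$.
\item If $c\in\M$, then $h(c)\in\M$.
\item If $c\notin\M$, then $h(c)\notin\M$ and $\Phi(h(c))\in\Delta'_{p'}$. The ratio of $\Phi(h(c))$ to $H\rho(\Phi(c))$ is a root of unity.
\item If $h(c)\in\DD'$, the multipliers $\lambda,\lambda'$ of the $\alpha$-fixed points of $Q_c,Q_{h(c)}$ satisfy $|\lambda'|\le|\lambda|^K$.
\end{enumerate}
\end{prop}
\begin{proof}
The maps $\pi_j$ preserve $\mu_c$, so $g_c$ does too. Hence $\psi_cg_c\psi_c^{-1}$ is a quadratic polynomial. The map $\psi_c\beta_cH^{-1}$ is conformal on $E'^*$, has the form $w+O(1/w)$, and conjugates $D$ to this polynomial. Together with \eqref{coef} this proves (1). Statement (2) holds because $g_c(K_c)\subset K_c$.

For (3), say that $w$ \emph{shadows} $z$ if the following holds. With $n\ge0$ minimal such that $D^nw\in E^*$, we have $Q_c^nz=\beta_c(D^nw)$; and for $i<n$, we have $Q_c^iz\in Y_j$ whenever $D^iw\in\Delta_j$. The point $w=\Phi(c)$ shadows $c$, since the forward images of the ray through $c$ do not cross the rays landing at $\alpha$. Shadowing is preserved by the maps $\pi_j^{\pm1}$ and their models. It is therefore preserved by the pair $(\rho_c,\rho)$, and by \eqref{model} also by the pair $(g_c,H^{-1}DH)$.

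Since $h(c)=\psi_c(\rho_c(c))$, for large $n$ we obtain $Q_{h(c)}^n(h(c))=\beta_{h(c)}(D^nH\rho w)$. So $h(c)\notin\M$ and $D^n\Phi(h(c))=D^nH\rho w$. Moreover $h(c)\in\psi_c(Y_{p'})$. By (1), the external ray through $h(c)$ leaves this domain through the image of the upper sides of $\Delta'_{p'}$. Hence $\Phi(h(c))\in\Delta'_{p'}$.

For (4), observe that $g_c^q=\pi_{p'}\rho_cQ_c=Q_c^q$ on $\overline Z$. Take a backward orbit $z_n\to\alpha$ of $Q_c^q$ in $\partial Z$. Then $|z_n-\alpha|\asymp|\lambda|^{-qn}$ and $|\psi_c(z_n)-\psi_c(\alpha)|\asymp|\lambda'|^{-qn}$. Now use that $\psi_c^{-1}$ is H\"older with exponent $1/K$.
\end{proof}

\section{Harvesting in the parameter plane}\label{harvest}

\begin{teor}\label{transfer}
For every $\mu$ as in \eqref{coef}, the map $h_\mu:\DD\to\C$ is $K$-quasiregular or constant, where $K=(1+k)/(1-k)$. Moreover $\dbar h_\mu=0$ almost everywhere on $\DD\cap\M$.
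\end{teor}

\subsection{Reduction to quadratic-like maps}

For small $\eps>0$ let $E_\eps=\{y\ge\gamma(\theta)+\eps\}$ and $E^*_\eps=D^{-1}(E_\eps)=\{y\ge\frac12\gamma(2\theta)+\frac\eps2\}$. Then $E_\eps\subset\operatorname{int}E^*_\eps$. So for every $c\in\DD$,
$$Q_c:\C\sm\beta_c(E^*_\eps)\to\C\sm\beta_c(E_\eps)$$
is quadratic-like. Let $\mu_c^\eps$ equal $\mu_c$ on $\beta_c(E^*_\eps)$, be $Q_c$-invariant on the complement of that set, and vanish on $K_c$. Define $h^\eps$ from $\mu^\eps_c$ as in \eqref{coef}.

The domain $\C\sm\beta_c(E^*_\eps)$ decreases to $\overline{\YY^*}$ as $\eps\to0$. Hence $\mu_c^\eps\to\mu_c$ almost everywhere, and $h^\eps(c)\to h_\mu(c)$ for each $c$. The $h^\eps$ are uniformly bounded, by the area theorem applied on $\{y>1\}$. Bounded $K$-quasiregular maps form a normal family, and their derivatives converge weakly in $L^2_{loc}$. It therefore suffices to prove Theorem \ref{transfer} for $h^\eps$, and we now fix $\eps$.

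For $|t|<1/k$ let $\psi_{c,t}$ be the normalized solution for $t\mu_c^\eps$, and put
$$b_{c,t}=\psi_{c,t}\circ\beta_c\quad\text{on }E^*,\qquad f_{c,t}=\psi_{c,t}Q_c\psi_{c,t}^{-1}.$$
The Beltrami coefficient of $b_{c,t}$ does not depend on $c$. Let $\Sigma=E^*_{\eps/2}$ and $\Sigma^+=E^*_{\eps/3}$, so that $\Sigma\subset\operatorname{int}\Sigma^+$ and $D\Sigma^+\subset\Sigma$. Omitting the indices, put $U=\C\sm b(\Sigma)$ and $V=\C\sm b(D\Sigma)$. Then $f:U\to V$ is quadratic-like and holomorphic near $\overline U$, and $f\circ b=b\circ D$. By Cauchy's formula, $b$ determines $f$ on $U$ and does so continuously.

\begin{lemma}\label{cont}
The map $b_{c,t}$ is holomorphic in $t$ and continuous in $(c,t)$. For fixed $t$, its restriction to $\Sigma$ determines $c$.
\end{lemma}
\begin{proof}
Holomorphy is the Ahlfors--Bers theorem. For continuity we follow the argument of Douady and Hubbard \cite{DH2}. Let $(c_n,t_n)\to(c,t)$.

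If $c\in\operatorname{int}\M$, the $\lambda$-lemma extends $\beta_{c_n}\beta_c^{-1}$ to global maps $\iota_n$ with dilatation tending to $1$. The coefficient of $\psi_{c_n,t_n}\iota_n$ tends uniformly to $t\mu_c^\eps$, and we are done.

Otherwise let $\psi$ be a limit of the $\psi_{c_n,t_n}$. Off $K_c$ the $\mu^\eps_{c_n}$ converge in measure, so $\psi$ has coefficient $t\mu^\eps_c$ there. If $c\notin\M$, then $K_c$ has area zero and $\psi=\psi_{c,t}$. If $c\in\partial\M$, let $\nu$ be the restriction to $K_c$ of the coefficient of $\psi$. It is $Q_c$-invariant, because $\psi Q_c\psi^{-1}$ is holomorphic near $\psi(K_c)$. The normalized solutions $\chi_s$ for $s\nu$ conjugate $Q_c$ to $Q_{c(s)}$, where $c(s)\in\M$ is holomorphic in $s$. As $c(0)\in\partial\M$, the function $c(s)$ is constant. Hence $\chi_1$ is the identity off $K_c$. Since $\psi\chi_1^{-1}=\psi_{c,t}$, we get $\psi=\psi_{c,t}$ off $K_c$. This proves continuity.

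If $b_{c,t}=b_{\tilde c,t}$ on $\Sigma$, then $f_{c,t}=f_{\tilde c,t}$ on $U$. So $\psi_{\tilde c,t}^{-1}\psi_{c,t}$ conjugates $Q_c$ to $Q_{\tilde c}$ on $\C$. It is conformal near infinity, hence off $K_c$, and it is conformal almost everywhere on $K_c$. Thus it is the identity.
\end{proof}

\subsection{The parameter curves}

Fix $(c,t)$. Let $o$ be the critical point of $f$ and $v=f(o)$. Consider the push-forward of quadratic differentials,
$$T\varphi(z)=\sum_{f(x)=z}\frac{\varphi(x)}{f'(x)^2}.$$
It satisfies $\int_V|T\varphi|\le\int_U|\varphi|$. If $\varphi$ is holomorphic, then $T\varphi$ is holomorphic except for at most a simple pole at $v$, with residue $\varphi(o)/f''(o)$.

Let $\mathcal X$ be the space of functions $\eta$, holomorphic near $\Chat\sm U$ and vanishing at $\infty$, such that $\eta\circ f-f'\eta$ extends holomorphically from a neighbourhood of $\partial U$ to $U$. The next proof uses the contraction of $T$ as in Thurston's theorem \cite{DH3}.

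\begin{lemma}\label{dim}
$\dim\mathcal X\le1$.
\end{lemma}
\begin{proof}
Let $A^1$ be the space of integrable holomorphic functions on $V$, and $A^1_o$ the hyperplane of those vanishing at $o$. The operator $T:A^1_o\to A^1$ is compact, because $U\Subset V$. So $1-T:A^1_o\to A^1$ is Fredholm of index $-1$. It is injective, since $\|T\varphi\|_1<\|\varphi\|_1$ for $\varphi\ne0$. Its range therefore has codimension one.

For $\eta\in\mathcal X$ put $\langle\eta,\varphi\rangle=\oint\eta\varphi\,dz$, along a curve in $V$ close to $\partial V$. This is a bounded functional on $A^1$, and its values on polynomials determine $\eta$. By a change of variables and Cauchy's theorem,
\begin{equation}\label{pair}
\langle\eta,T\varphi-\varphi\rangle=\oint(\eta\circ f-f'\eta)\frac{\varphi}{f'}\,dz=0\qquad\text{for }\varphi\in A^1_o,
\end{equation}
where the last integral is taken close to $\partial U$. So $\mathcal X$ embeds in the annihilator of the range.
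\end{proof}

\begin{lemma}\label{secant}
Let $c_n\ne\tilde c_n$ both tend to $c$, let $t_n\to t$, and let $\delta_n=\max_\Sigma|b_{c_n,t_n}-b_{\tilde c_n,t_n}|$. Along a subsequence, $(b_{c_n,t_n}-b_{\tilde c_n,t_n})/\delta_n$ converges locally uniformly in $\operatorname{int}\Sigma^+$ to $\eta\circ b$, where $0\ne\eta\in\mathcal X$.
\end{lemma}
\begin{proof}
Write $b_n,\tilde b_n,f_n,\tilde f_n$ for the maps involved. By Lemma \ref{cont}, $0<\delta_n\to0$. We have
\begin{equation}\label{diff}
(f_n-\tilde f_n)\circ b_n+\big(\tilde f_n\circ b_n-\tilde f_n\circ\tilde b_n\big)=(b_n-\tilde b_n)\circ D.
\end{equation}
On $\partial\Sigma$ this gives $(f_n-\tilde f_n)\circ b_n=O(\delta_n)$. By the maximum principle, $f_n-\tilde f_n=O(\delta_n)$ on $\C\sm b_n(\Sigma)$. Now apply \eqref{diff} on $\Sigma^+\sm\Sigma$. There $f'\circ b$ stays away from zero and $b_n-\tilde b_n\to0$ uniformly, so $b_n-\tilde b_n=O(\delta_n)$.

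The maps $b_n$ and $\tilde b_n$ have the same Beltrami coefficient. Hence $(b_n-\tilde b_n)\circ b_n^{-1}/\delta_n$ is a bounded sequence of holomorphic functions vanishing at $\infty$. Any limit $\eta$ has maximum modulus $1$ on $b(\Sigma)$. Dividing \eqref{diff} by $\delta_n$ and passing to the limit shows that $\eta\in\mathcal X$.
\end{proof}

Fix $(c_*,t_*)$ and a generator $\eta$ of the corresponding space $\mathcal X$. Choose $w_0$ of large modulus with $\eta(b_{c_*,t_*}(w_0))\ne0$, and put $\ell(c,t)=b_{c,t}(w_0)$. By Lemmas \ref{dim} and \ref{secant}, on a product neighbourhood of $(c_*,t_*)$,
\begin{equation}\label{inj}
|\ell(c,t)-\ell(\tilde c,t)|\ge\mathrm{const}\cdot\max_\Sigma|b_{c,t}-b_{\tilde c,t}|
\end{equation}
with a positive constant. So $\ell(\cdot,t)$ is injective there, and hence open.

Apply the two lemmas again, at an arbitrary point of this neighbourhood. By \eqref{inj}, the generator of $\mathcal X$ at that point does not vanish at $b(w_0)$. So for each $w\in\operatorname{int}\Sigma^+$, the difference quotients of $b_{c,t}(w)$ with respect to $\ell(c,t)$, for fixed $t$, have a limit. In other words, $b_{c,t}(w)$ is a holomorphic function of $\ell(c,t)$.

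Thus the charts $\ell(\cdot,t)$ make $\DD$ into a Riemann surface $\DD_t$, on which all the functions $c\mapsto b_{c,t}(w)$ are holomorphic. The structure $\DD_0$ is the standard one. The function $h^\eps$ is holomorphic on $\DD_1$, since it is a Laurent coefficient of $b_{c,1}$.

Near $(c_*,t_*)$, the maps $\ell(\cdot,t)\circ\ell(\cdot,t_*)^{-1}$ form a holomorphic motion. Cover a disc $|t|\le r<1/k$ by finitely many such neighbourhoods, starting from $t=0$. We find that near $c_*$ the structure $\DD_t$ is given by a Beltrami coefficient $\kappa_t$ which depends holomorphically on $t$, with $\kappa_0=0$. The Schwarz lemma gives $\|\kappa_t\|_\infty\le|t|/r$. Letting $r\to1/k$ we obtain $\|\kappa_1\|_\infty\le k$. This proves the first assertion of Theorem \ref{transfer}.

\subsection{No dilatation on the Mandelbrot set}

It remains to show that $\kappa_1=0$ almost everywhere on $\M$. We prove that $\partial_t\kappa_t=0$ almost everywhere on $\M$, at every $t_*$.

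Take $c_*\in\DD\cap\M$, and use $u=\ell(c,t_*)$ as parameter in a small disc $N$ around $u_*=\ell(c_*,t_*)$. Let $N_\M\subset N$ correspond to $\M$, and let $\dot\ell(u)=\partial_t\ell(c,t_*)$. The derivative at $t_*$ of the Beltrami coefficient of the above motion is $\dbar\dot\ell$. In particular $\dbar\dot\ell$ is bounded. We must prove the following.

\begin{prop}\label{conformal}
If $N$ is small, then $\dbar\dot\ell=0$ almost everywhere on $N_\M$.
\end{prop}

\begin{proof}
We index by $u$ the objects belonging to $(c,t_*)$. The conformal maps $B_u=b_u\circ b_{u_*}^{-1}$ are holomorphic in $u$, and hence so is $f_u$. Choose a Jordan domain $V^+$ slightly larger than $V_{u_*}$, and shrink $N$. We may then assume that $V_u\Subset V^+$, that $u\notin\overline{V^+}$, and that $f_u:U_u^+\to V^+$ is quadratic-like and holomorphic near $\overline{U_u^+}$. We may also assume that all the $U_u^+$ lie in one compact set, which is contained in every $V_u$. Let $T_u$ be the push-forward by this map.

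\emph{Step 1: a series for $\dot\ell$.}
Let $\nu_u$ be the derivative at $t_*$ of the Beltrami coefficient of $\psi_{c,t}\psi_{c,t_*}^{-1}$. It is bounded, it is $f_u$-invariant on $U_u$, and it vanishes on the filled Julia set. Outside $U_u$ it equals $(B_u)_*\nu$, where $\nu=\nu_{u_*}$. The variational formula reads
$$\dot\ell(u)=\int_\C\nu_u\varphi_u,\qquad\text{where }\varphi_u(z)=\frac1{\pi(u-z)}.$$
The integral over $\C\sm V_u$ is holomorphic in $u$, as the substitution $B_u$ shows. Put $\mathcal A_u=V_u\sm U_u$ and $\mathcal A=\mathcal A_{u_*}$. The integral over $V_u$ equals $\sum_{n\ge0}J_n(u)$, where
$$J_n(u)=\int_{\mathcal A_u}\nu_u\,T_u^n\varphi_u=\int_{\mathcal A}\nu\cdot(T_u^n\varphi_u)\circ B_u\cdot(B_u')^2 .$$
The sum $\sum|J_n|$ is uniformly bounded.

The function $T_u^n\varphi_u$ has at most simple poles, at the points $v_j=f_u^j(v)$ with $j<n$. For $u\in N_\M$ these points avoid $\overline{\mathcal A_u}$. So $J_n$ is holomorphic near $N_\M$.

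For $u\notin N_\M$ there is a unique $m=m(u)$ with $v_m\in\mathcal A_u$. Put $x_j(u)=B_u^{-1}(v_j)$ when $v_j$ is near $\overline{\mathcal A_u}$. Locally in $u$, $J_n$ is a holomorphic function plus at most two terms $R_j(u)\,\mathcal C(x_j(u))$. Here $R_j$ is the residue at $x_j$ of the factor multiplying $\nu$, and $\mathcal C(x)=\int_{\mathcal A}\nu(z)(z-x)^{-1}$. Since $\dbar\mathcal C=-\pi\nu\,1_{\mathcal A}$, only $j=m$ contributes to $\dbar J_n$. The pole at $v_m$ is created at $v$ and then pushed forward $m$ times. Hence
$$\res_{v_m}T_u^n\varphi_u=\frac{(T_u^{n-m-1}\varphi_u)(o)}{f_u''(o)\,(f_u^m)'(v)}\quad\text{for }n>m,$$
and this residue is zero for $n\le m$. So, almost everywhere off $N_\M$,
\begin{equation}\label{gs}
G_s(u):=\sum_{n\ge0}s^n\,\dbar J_n(u)=\omega(u)\,s^{m+1}\sum_{n\ge0}s^n(T_u^n\varphi_u)(o),
\end{equation}
where $\omega$ does not depend on $s$ and is locally bounded.

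Off $N_\M$ the map $f_u$ is expanding on its Julia set. So $\|T_u^n\varphi_u\|_1\le\int_{f_u^{-n}V^+}|\varphi_u|$ decays exponentially, locally uniformly in $u$, and so does $(T_u^n\varphi_u)(o)$. Thus \eqref{gs} converges for $|s|\le1$, and $G_1=\dbar\dot\ell$ off $N_\M$. In particular $G_1$ is bounded. We put $G_s=0$ on $N_\M$.

\emph{Step 2: determinants.}
Let $A^2$ be the Bergman space of $V^+$, and define
$$S_u\varphi=T_u\Big(\varphi-\frac{\varphi(o)}{\varphi_u(o)}\varphi_u\Big).$$
This operator preserves $A^2$, and it factors through the restriction to a fixed relatively compact subdomain. So it is of trace class and depends continuously on $u$ in the trace norm. Hence $\mathcal G_u(s)=\det(1-sS_u)$ is continuous in $(u,s)$; see \cite{Si} for determinants.

We claim that $\mathcal G_{u_*}(1)\neq0$. Suppose that $S_{u_*}\varphi=\varphi$, and write $\varphi=\varphi_0+\lambda\varphi_{u_*}$ with $\varphi_0(o)=0$. Then $T\varphi_0-\varphi_0=\lambda\varphi_{u_*}$. By \eqref{pair}, $0=\lambda\langle\eta,\varphi_{u_*}\rangle=2i\lambda\eta(u_*)$. By the choice of $w_0$ we get $\lambda=0$. So $T\varphi=\varphi$, and $\varphi=0$. This proves the claim. Shrinking $N$, we may assume that $\mathcal G_u(s)/\mathcal G_u(1)$ is bounded for $u\in N$ and $|s|\le1$.

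For $u\notin N_\M$, let $\mathcal Q_u$ be spanned by $A^2$ and by the functions $1/(z-v_j)$ for $0\le j\le m$, with $j=m+1$ added if $v_m\in\overline{U_u^+}$. Both $T_u$ and $S_u$ act on $\mathcal Q_u$ as trace class operators. The operator $S_u$ creates no pole at $v$, so it is nilpotent on $\mathcal Q_u/A^2$, and its determinant on $\mathcal Q_u$ is again $\mathcal G_u$.

Let $a_1,a_2,\dots$ be the eigenvalues of $T_u$ on $\mathcal Q_u$, with multiplicity and in order of decreasing modulus. We have $|a_n|<1$, because $T_u$ strictly decreases the $L^1(V^+)$-norm. Put $\mathcal F_u(s)=\det(1-sT_u)=\prod(1-sa_n)$. The formula for a perturbation of rank one gives
$$\frac{\mathcal G_u(s)}{\mathcal F_u(s)}=1+s\,\frac{((1-sT_u)^{-1}T_u\varphi_u)(o)}{\varphi_u(o)}=\frac{((1-sT_u)^{-1}\varphi_u)(o)}{\varphi_u(o)}.$$
Comparing with \eqref{gs}, we obtain
\begin{equation}\label{ratio}
G_s(u)=G_1(u)\,\frac{\mathcal G_u(s)}{\mathcal G_u(1)}\;s^{m+1}\prod_n\frac{1-a_n}{1-sa_n}.
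\end{equation}

\emph{Step 3: counting eigenvalues.}
Uniformize $V^+$ by $\D$, and take $r<1$ such that all the $U_u^+$ lie in the disc of radius $r$. Suppose that $\varphi$ is holomorphic and vanishes to order $j$ at the centre. By subharmonicity,
$$\|T_u\varphi\|_1\le\int_{U_u^+}|\varphi|\le r^j\|\varphi\|_1.$$
Such $\varphi$ form a subspace of $\mathcal Q_u$ of codimension at most $m+2+j$.

Consider an invariant subspace of dimension $n$ on which $T_u$ has the eigenvalues $a_1,\dots,a_n$. By John's theorem it carries a Hermitian norm within a factor $\sqrt n$ of the $L^1$-norm. For this norm all the singular values of $T_u$ are at most $\sqrt n$, and at least $n-m-2-j$ of them are at most $\sqrt n\,r^j$. Their product is $|a_1\cdots a_n|\ge|a_n|^n$. For $n\ge2m+4$ we take $j=\lfloor n/4\rfloor$ and find $|a_n|\le\sqrt n\,r^{\lfloor n/4\rfloor/4}$. Therefore
\begin{equation}\label{tail}
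\sum_{n>2m+4}|a_n|\le C_1,
\end{equation}
with $C_1$ independent of $u$.

\emph{Step 4: conclusion.}
For $s\in\D$ let $\sigma(s)=\max_{|a|\le1}|1-a|/|1-sa|$. This is a continuous function, and $\sigma(s)=2/(1+s)$ for $0\le s<1$. Since $4s<(1+s)^2$, the interval $[0,1)$ lies in one component $\Omega$ of the open set $\{s\in\D:|s|\sigma(s)^2<1\}$.

In \eqref{ratio} we bound each of the first $2m+4$ factors of the product by $\sigma(s)$, and the others by $1+|a_n||1-s|/(1-|s|)$. With \eqref{tail} this gives
\begin{equation}\label{dom}
\|G_s\|_{L^\infty(N)}\le C_2\,\sigma(s)^2\exp\Big(C_1\frac{|1-s|}{1-|s|}\Big),\qquad s\in\Omega .
\end{equation}
The escape time $m$ has disappeared. The right hand side is locally bounded in $\Omega$, and it is bounded on $[0,1)$.

Let $\phi$ be a test function on $N$. By \eqref{dom}, $s\mapsto\int\phi\,G_s$ is holomorphic on $\Omega$. Its Taylor coefficients at $0$ are $\int\phi\,\dbar J_n$. The function $s\mapsto-\int\dbar\phi\cdot\sum s^nJ_n$ is holomorphic on $\D$ and has the same coefficients. So the two functions agree on $[0,1)$. Let $s\to1$ and use dominated convergence on both sides. We obtain $\dbar\dot\ell=G_1$ as distributions on all of $N$, and $G_1$ vanishes on $N_\M$.
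\end{proof}

This completes the proof of Theorem \ref{transfer}.

\subsection{The homeomorphism between the limbs}

\begin{teor}\label{homeo}
The map $h$ is a quasiconformal homeomorphism $\DD\to\DD'$. It is conformal almost everywhere on $\M$, and off $\M$ it equals $\Phi^{-1}H_0\Phi$, where $H_0:\Delta_p\to\Delta'_{p'}$. Extended by $h(c_0)=c_0'$, it equals $\Phi^q_{pp'}$ on $L$ and $\xi$ on $\M_{p/q}$.
\end{teor}
\begin{proof}
By Theorem \ref{transfer}, $h$ is continuous. So the root of unity in Proposition \ref{surgery}(3) is constant on the connected set $\DD\sm\M$. The corresponding rotation maps $\operatorname{int}\Delta'_{p'}$ into $\Delta'_{p'}$, so it is trivial. This gives the formula off $\M$.

In particular $h$ is not constant, so it is open. Its image lies in $\M\cup\DD'$, whose interior is disjoint from $\partial\DD'$. As the image is connected, $h(\DD)\subset\DD'$.

The map $h:\DD\to\DD'$ is proper. Along the oblique rays this follows from the formula. At $c_0$ it follows from Proposition \ref{surgery}(4), because $c_0'$ is the only point of $\overline{\DD'}$ at which $\alpha$ is not repelling. Every point of $\DD'\sm\M$ has exactly one preimage. Hence $h$ has degree one and is a homeomorphism.

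By Lindel\"of's theorem, $h$ sends the landing point of the ray of argument $\theta$ to that of the ray of argument $\Theta(\theta)$. So $h=\Phi^q_{pp'}$ at all Misiurewicz points of $L$, and these are dense in $\partial L$. Both maps are continuous on $L$ and holomorphic in its interior, so they agree on $L$.

The tuning formula for $\M_{p/q}$ replaces the binary digits $0$ and $1$ of an argument by the branches $A_0$ and $A_q$. By \eqref{Theta}, $\Theta$ respects this coding. So $h=\xi$ at the Misiurewicz points of $\M_{p/q}$. Since $\xi$ is holomorphic in the interior \cite{DH2}, the same argument gives $h=\xi$ on $\M_{p/q}$.
\end{proof}

\section{Extension of $h$ to a neighbourhood of the limb}\label{ext}

In this section $C$, $O(\cdot)$ and $\asymp$ refer to absolute constants.

\subsection{An extension lemma}

The map $\Theta$ can distort ratios of lengths by as much as $2^{\mathrm{const}\cdot q^2}$. The Beurling--Ahlfors estimate would therefore give a very poor bound, and we use the following lemma instead.

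\begin{lemma}\label{extension}
Let $f$ be an increasing homeomorphism of $\R$, and let $1\le N_1\le N_2$. Suppose that for all intervals $J,J_1,J_2$ with $J\subset J_1\cap J_2$, $|J_1|\le2|J|$ and $|fJ_2|\le2|fJ|$, the two numbers
$$\log_2\frac{|fJ_1|}{|fJ|},\qquad\log_2\frac{|J_2|}{|J|}$$
are at most $N_2$, and the smaller one is at most $N_1$. Then $f$ has a $CN_1N_2$-quasiconformal extension to the upper half-plane $\HH$.
\end{lemma}
\begin{proof}
Identify $x+iy\in\HH$ with the interval $[x-y,x+y]$. Then $J\mapsto fJ$ is a homeomorphism $G$ of $\HH$ which extends $f$. Tile $\HH$ by dyadic squares $B$ whose side $l(B)$ is between $1/400$ and $1/100$ of their distance to $\R$. Let $B^*$ be the concentric square of triple size. The intervals $J\in B^*$ have a common point, and they lie in one interval $\widehat B$ with $|\widehat B|\le2|J|$.

Write $B\sim B'$ if there is $J\in B^*$ with $fJ\in B'^*$. A given $B$ is related to boundedly many $B'$ of each size, and conversely. Apply the hypothesis with $J_1=\widehat B$ and $J_2=f^{-1}\widehat{B'}$. It shows first that each $B$, and each $B'$, belongs to $O(N_2)$ related pairs. Call a pair of the first kind if $|f\widehat B|\le2^{N_1}|fJ|$ for some such $J$, and of the second kind otherwise. Each $B$ belongs to $O(N_1)$ pairs of the first kind, and each $B'$ belongs to $O(N_1)$ pairs of the second kind. Apply the Cauchy--Schwarz inequality to each kind separately. For any numbers $m_{B'}\ge0$ we get
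\begin{equation}\label{schur}
\sum_BM_B^2\le CN_1N_2\sum_{B'}m_{B'}^2,\qquad\text{where }M_B=\sum_{B'\sim B}m_{B'}.
\end{equation}

Let $P\subset\R\cup\{\infty\}$ be a finite set containing $0,1,\infty$. Let $F$ be the extremal quasiconformal self-map of $\HH$ which agrees with $f$ on $P$, and let $K$ be its dilatation. By normality it suffices to bound $K$ independently of $P$, and we may assume $K>1$. We use Teichm\"uller's theorem on the double. There are integrable holomorphic quadratic differentials $\varphi,\varphi'$ on $\HH$, real on the boundary, in whose natural coordinates $F(x+iy)=Kx+iy$. Thus $\|\varphi'\|_1=K\|\varphi\|_1$.

Almost every horizontal trajectory $\tau$ of $\varphi$ is a cross-cut. It joins points $a,b$ on two sides of the polygon $(\HH,P)$. The double of $F(\tau)$ is a closed trajectory, so it is shortest in its homotopy class \cite[\S17]{St}. The points $f(a),f(b)$ lie on the same sides as the ends of $F(\tau)$. Hence their distance in the metric $|\varphi'|^{1/2}$ is at least $K\int_\tau|\varphi|^{1/2}$.

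Let $m_{B'}$ be the diameter of $B'$ in this metric. By subharmonicity $m_{B'}^2\le C\int_{B'^*}|\varphi'|$, so $\sum m_{B'}^2\le C\|\varphi'\|_1$. The diameter of $G(B^*)$ is at most $M_B$. Consider the metric
$$\varrho=\sum_B\frac{M_B}{l(B)}\,1_{B^*}.$$
An arc which starts in $B$ and runs until it first leaves $B^*$ has $\varrho$-length at least $M_B$. Cut $\tau$ into such arcs. We see that $\int_\tau\varrho$ is at least the distance from $f(a)$ to $f(b)$, and hence at least $K\int_\tau|\varphi|^{1/2}$. By \eqref{schur}, $\int_\HH\varrho^2\le CN_1N_2K\|\varphi\|_1$. Integrating over the trajectories gives
$$K\|\varphi\|_1\le\int_\HH\varrho\,|\varphi|^{1/2}\le(CN_1N_2K)^{1/2}\|\varphi\|_1 .$$
Thus $K\le CN_1N_2$.
\end{proof}

\subsection{Extension to the wake}

\begin{prop}\label{wake}
There is a $Cq^3$-quasiconformal homeomorphism $h_1:W\to W'$ which agrees with $h$ on $L\sm\{c_0\}$ and is conformal almost everywhere there. It extends to a homeomorphism of the closures which preserves potential on the boundary rays.
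\end{prop}
\begin{proof}
Let $f=\Theta$ on $[0,1]$, and let $f$ be the identity on the rest of $\R$. For $n\ge0$, the \emph{cells of generation $n$} are the intervals $A_{i_1}\cdots A_{i_n}[0,1]$ and their integer translates. The cells of generation $-n$ are the dyadic intervals of length $2^n$. The cells form a nested grid, and their images under $f$ form a second one.

In both grids, the ratio of a cell to each of its children lies in $[2,2^q]$. In both grids, two neighbouring cells of the same generation have ratio at most $2^q$. Indeed, for positive generations they are either children of one cell, or they come from two neighbours of the previous generation by the same contraction $2^{-q}$.

For an interval $J$, let $n(J)$ be the least generation of a cell contained in $J$. Then $J$ is covered by two neighbouring cells of generation $n(J)-1$. Let $x\in J$ be a point that is not an end point of any cell. Let $2^{-S_n}$ be the length of the cell of generation $n$ containing $x$, and $2^{-S_n'}$ the length of its image. It follows that
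$$-\log_2|J|=S_{n(J)}+O(q),\qquad-\log_2|fJ|=S'_{n(J)}+O(q).$$
The increments of $S_n$ and of $S_n'$ lie in $[1,q]$.

Take $J,J_1,J_2$ as in Lemma \ref{extension}, and use the same $x\in J$ for all three. Put $n=n(J)$ and $n_i=n(J_i)\le n$. We have $S_n-S_{n_1}=O(q)$ and $S'_n-S'_{n_2}=O(q)$. Hence $n-n_i=O(q)$, so $S'_n-S'_{n_1}$ and $S_n-S_{n_2}$ are $O(q^2)$. If $n_1\ge n_2$, then $S_n'-S'_{n_1}=O(q)$. Otherwise $S_n-S_{n_2}=O(q)$. So Lemma \ref{extension} applies with $N_1=O(q)$ and $N_2=O(q^2)$.

Conjugate the resulting extension by a fixed quasiconformal map $\HH\to\operatorname{int}\Delta$ which is the identity on $[0,1]$. We obtain a $Cq^3$-quasiconformal homeomorphism $H_1$ of $\Delta$ with the same boundary values as $H_0$.

The map $H_0^{-1}H_1$ of $\Delta_p$, extended by the identity, is quasiconformal on $\C\sm\overline\D$ and is the identity on the unit circle. It therefore moves points by a bounded hyperbolic distance. So its conjugate by $\Phi$, extended by the identity on $\M$, is a homeomorphism $\chi$ of $\C$. By the gluing lemma, $\chi$ is quasiconformal, and it is conformal almost everywhere on $\M$.

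On $\DD$ put $h_1=h\circ\chi$. This map equals $\Phi^{-1}H_1\Phi$ off $\M$. By Theorem \ref{homeo} it is conformal almost everywhere on $\M$. So it is $Cq^3$-quasiconformal. On $W\sm\DD$, let $h_1$ be the conjugate by $\Phi$ of the rotation that takes $I_p$ to $I'_{p'}$. The two definitions match, and $h_1$ extends to the closures of the Jordan domains $W,W'\subset\Chat$.
\end{proof}

\subsection{Extension across the root}

We use perturbed Fatou coordinates in the following form (\cite{Sh}; see \cite[\S2.3]{K} for a statement covering all $p/q$). There is a constant $a\ne0$ such that the following holds, with $\zeta=a/(c-c_0)$ and with $\tau=\pm\zeta$ for either choice of sign.

\begin{quote}
For every $b>0$ there is $R>0$ such that, when $\Re\tau>R$ and $|\Im\tau|<b$, there is a univalent map $\Psi_\tau$ on $\{-1<\Re z<\Re\tau-R\}$, holomorphic in $\tau$, with
$$\Psi_\tau(0)=c,\qquad\Psi_\tau(z+1)=Q_c^q(\Psi_\tau(z)).$$
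As $\Re\tau\to\infty$, the maps $z\mapsto\Psi_\tau(\tau+z)$ converge locally uniformly on $\{\Re z<-R\}$ to a repelling Fatou parameter $\Psi$ of $Q_{c_0}^q$, which does not depend on $b$.
\end{quote}

Parametrize each ray by $s\in\R$, so that its point with parameter $s$ has potential $2^{-qs}$. The next lemma is the \emph{tour de valse} of \cite{DH1}. A stronger form is in \cite[\S4]{LP2}.

\begin{lemma}\label{valse}
In the coordinate $\zeta$, the two boundary rays of $W$ are curves
$$\Gamma_\pm(s)=\pm s+\varpi_\pm(s)+o(1)\qquad\text{as }s\to+\infty,$$
where $\varpi_\pm$ are continuous and $1$-periodic.
\end{lemma}
\begin{proof}
Fix a sign. The petal of $\Psi$ contains the end of a ray of some argument $\theta\in\OO$. Write $r_c(s)$ for the dynamical ray of $Q_c$ with this argument. For large $s$ we have $r_{c_0}(s)=\Psi(z(s))$, where $z(s+1)=z(s)-1$. Take $b>\sup|\Im z(s)|+2$, and then take $s_0$ large.

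For $s\in[s_0,s_0+1]$ and large $\Re\tau$ we can write $r_c(s)=\Psi_\tau(\tau+z_\tau(s))$. Here $z_\tau(s)$ is holomorphic in $\tau$ and tends to $z(s)$ uniformly. Extend $z_\tau$ to all $s$ by $z_\tau(s+1)=z_\tau(s)-1$. By Rouch\'e's theorem, for large $s$ the equation $\tau+z_\tau(s)=0$ has a solution $\tau(s)=-z(s)+o(1)$, continuous in $s$.

Let $c=c(s)$ be the corresponding parameter, and choose $n$ with $s-n\in[s_0,s_0+1]$. Then
$$Q_c^{qn}(c)=\Psi_\tau(n)=\Psi_\tau(\tau+z_\tau(s-n))=r_c(s-n).$$
So $c(s)$ has potential $2^{-qs}$, and its argument is an iterated preimage of $\theta$. This argument is continuous in $s$, so it is constant. Thus $c(s)$ traces a parameter ray landing at $c_0$. The two signs give two different rays, and these are the boundary rays of $W$.
\end{proof}

\begin{lemma}\label{outside}
There is a conformal map $X:\Chat\sm\overline W\to\HH$ with $X(c_0)=\infty$ and with the following property. If $x(s)\in\R$ is the image of the point with parameter $s$ on either boundary ray, then $|x(s)|/s\to1$, and $2^{-Cq}\le|dx/ds|\le2^{Cq}$ for all large $s$.
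\end{lemma}
\begin{proof}
Work in the coordinate $\zeta$. By Lemma \ref{valse}, the boundary of our domain $\Omega$ lies in a horizontal strip and joins its two ends. Changing the sign of $a$ if necessary, we may assume that $\Omega$ contains an upper half-plane. By the Herglotz representation of $\Im X^{-1}$, we can scale $X$ so that $\Im X-\Im\zeta$ is bounded.

We treat $\Gamma=\Gamma_+$; the other ray is symmetric. Through the formula $\Phi^{-1}(\exp(2\pi i\theta+2^{-qs}))$, the curve $\Gamma$ extends univalently to the half-strip where $|\Im s|<\pi/(2q\log2)$ and $\Re s$ is large. One half of this half-strip is mapped into $\Omega$. By Schwarz reflection, $x=X\circ\Gamma$ is univalent on the whole half-strip. Koebe's theorem gives $|x''/x'|\le Cq$ for large real $s$. It therefore suffices to show that $x(s+1)-x(s)\to1$.

The maps $\Gamma(s+n)-n$ converge to a univalent map $\Gamma^\infty$ of the strip, with $\Gamma^\infty(s+1)=\Gamma^\infty(s)+1$. So the domains $\Omega-n$ converge to the periodic domain $\Omega^\infty$ above $\Gamma^\infty(\R)$. After subtracting real constants and passing to a subsequence, the maps $X(\zeta+n)$ converge to a conformal map $X^\infty:\Omega^\infty\to\HH$ with $\Im X^\infty-\Im\zeta$ bounded. By reflection in the variable $s$, the convergence holds on the boundary as well.

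The function $X^\infty(\zeta+1)-X^\infty(\zeta)$ has bounded imaginary part, which vanishes on the boundary. So it is constant. The constant is $1$, because the derivative of $X^\infty$ tends to $1$ as $\Im\zeta\to+\infty$. This holds for every subsequential limit, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ and $X'$ be given by Lemma \ref{outside} for $W$ and $W'$. The map $f=X'\circ h_1\circ X^{-1}$ is an increasing homeomorphism of $\R$. Since $h_1$ preserves potential, $f(x)/x\to1$ at $\pm\infty$, and the derivative of $f$ lies between $2^{-Cq}$ and $2^{Cq}$ near $\pm\infty$. Replace $f$ on a large interval by the affine map with the same end values. The new map is $2^{Cq}$-bi-Lipschitz. By Lemma \ref{extension}, with $N_1=N_2=O(q)$, it has a $Cq^2$-quasiconformal extension $F$ to $\HH$.

Let $N$ be a small disc around $c_0$. Define $\widehat h=h_1$ on $\overline W\cap(W\cup N)$, and $\widehat h=X'^{-1}FX$ on $N\sm\overline W$. The definitions agree along the two rays. So $\widehat h$ is a homeomorphism of $W\cup N$ onto its image. It is $Cq^3$-quasiconformal, because analytic arcs and points are removable.

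Restrict $\widehat h$ to a smaller Jordan neighbourhood of the full continuum $L$. This restriction extends to a quasiconformal homeomorphism of $\C$ \cite[Theorem II.8.1]{LV}. Theorem \ref{homeo} and Proposition \ref{wake} show that it extends $\Phi^q_{pp'}$ and satisfies (a) and (c).
\end{proof}

\section{The exponent is optimal}\label{lower}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $p=q-1$ and $p'=1$, and assume $q\ge4$. Then $e_1=1$ and $e_1'=q-1$, so
$$A_1(x)=2^{-q}+\tfrac12x,\qquad A_1'(x)=2^{-q}+2^{1-q}x .$$

Let $\widetilde h$ be a $K$-quasiconformal extension of $\Phi^q_{pp'}$ to a neighbourhood of $L$. Choose an arc $J\subset I_p$ whose two end rays land at a common point of $L\sm\{c_0\}$. As $y\to0$, the points $\Phi^{-1}(\theta,y)$ with $\theta\in J$ accumulate only on a compact subset of $L\sm\{c_0\}$. Near this set $\M$ coincides with $L$, and near its image $\M$ coincides with $L'$. Hence $F=\Phi\widetilde h\Phi^{-1}$ is $K$-quasiconformal on a one-sided neighbourhood of $J$, and its values approach the unit circle as $y\to0$. So $F$ extends continuously to the interior of $J$.

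The boundary values of $F$ are given by $\Theta$. Indeed, the landing point of a dyadic ray of argument $\theta$ has only one access from $\C\sm\M$. By Theorem \ref{homeo} the same holds for its image. So $F(\theta)=\Theta(\theta)$ by Lindel\"of's theorem, and dyadic arguments are dense.

Choose a very small cell $A_{i_1}\cdots A_{i_n}[0,1]$ in the interior of $J$, and rescale both it and its image to $[0,1]$. By \eqref{Theta}, the boundary values of $F$ are again $\Theta$. Let $m=\lfloor q/2\rfloor$, and consider the intervals $[0,A_1^m(0)]$ and $[A_1^m(1),1]$.

We have $A_1^m(0)<2^{1-q}$ and $A_1^m(1)>2^{-m}$. So every curve in the half-plane which joins these two intervals crosses the half-annulus $2^{1-q}<|z|<2^{-m}$. The family of such curves has modulus at most
$$\frac{\pi}{(q-1-m)\log2}.$$

On the other hand, $A_1'^m(0)\ge2^{-q}$, and $A_1'^m[0,1]$ has length $2^{-m(q-1)}$. So the two image intervals are joined by all the semicircles with centre $A_1'^m(0)$ and radius between $2^{-m(q-1)}$ and $2^{-q}$. These semicircles lie in the image of $F$, because the cell is small. Their family has modulus $(m(q-1)-q)\log2/\pi$. Therefore
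$$K\ge\Big(\frac{\log2}{\pi}\Big)^2(q-1-m)\big(m(q-1)-q\big)\ge\frac{q^3}{C}.$$
For $q\le3$ the statement is trivial.
\end{proof}

\end{document}
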